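\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\dR}{\mathbb R}
\newcommand{\dS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ov}{\overline}
\newcommand{\step}[1]{\medskip\underline{\emph{Step #1.}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Optimisation of the Robin eigenvalue]{Optimisation of the lowest Robin eigenvalue under a volume constraint: spherical shells at strong coupling and balls at weak coupling}
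\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximisation of the lowest eigenvalue of the Laplacian with an attractive Robin boundary condition among all bounded Lipschitz open sets of a given volume, in any dimension $d\ge2$.

We prove that for every sufficiently strong coupling the maximiser exists, is unique up to translations, and is a spherical shell. For every sufficiently weak coupling it is the ball. This establishes a conjecture of Antunes, Freitas and Krej\v{c}i\v{r}\'ik outside a compact interval of couplings, with no assumption on convexity or topology. The result for shells is new even in the plane. We also show, for all couplings, that the best hole of a given volume in a ball is the concentric ball.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and state of the art}
In the classical isoperimetric inequalities for the lowest eigenvalue of the Laplacian, the optimal set is a ball. This paper deals with a problem in which the optimal set changes its topology as a parameter varies.

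By a \emph{domain} we mean a non-empty bounded open set $\Omega\subset\dR^d$, $d\ge2$, with Lipschitz boundary. It need not be connected. Its lowest Robin eigenvalue is
\begin{equation}\label{Rayleigh}
 \lambda_1^\alpha(\Omega):=\inf_{0\ne u\in W^{1,2}(\Omega)}
 \frac{\int_\Omega|\nabla u|^2+\alpha\int_{\p\Omega}u^2}{\int_\Omega u^2}\,.
\end{equation}
For $\alpha>0$, the ball minimises \eqref{Rayleigh} at fixed volume \cite{Bossel,Daners}. For $\alpha<0$, Bareket \cite{Bareket} conjectured that the disk is the maximiser in the plane, and the ball is indeed a local maximiser \cite{FNT}. However, Freitas and Krej\v{c}i\v{r}\'ik \cite{FK} found that spherical shells
\[
 A_{R_1,R_2}:=\{x\in\dR^d: R_1<|x|<R_2\}
\]
do better when $|\alpha|$ is large. Guided by numerical experiments, Antunes, Freitas and Krej\v{c}i\v{r}\'ik \cite{AFK} then conjectured that the maximiser is a ball for weak coupling and a spherical shell for strong coupling. Maximisers are known to exist in a relaxed sense \cite{BC}.

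Under a perimeter constraint the ball is the maximiser for all $\alpha<0$. This was shown in \cite{AFK} in the plane, in \cite{BFNT} for convex sets, and recently by Zhao \cite{Zhao} in general. Under the volume constraint, the ball is known to be optimal at weak coupling in the plane \cite{FK}, and among convex sets in any dimension \cite{GKP}. The strongest planar result is the following computer-assisted theorem of Dai, Sun and Zhang.

\setcounter{thm}{-1}
\begin{thm}[{\cite[Thm.~1.1]{DSZ}}]\label{thm0}
The disk maximises $\lambda_1^\alpha$, $\alpha<0$, among planar domains of area $\pi$ if, and only if, $|\alpha|\le\beta_c\approx4.1115$. At $|\alpha|=\beta_c$ it ties with one annulus.
\end{thm}

To our knowledge, the maximiser has not been identified for any coupling at which the ball fails to be optimal.

The inner boundary of a shell leads to the exterior Robin problem of Krej\v{c}i\v{r}\'ik and Lotoreichik \cite{KL1,KL2}. They proved that the exterior of a disk is optimal among exteriors of simply connected planar sets of a given area, and that the analogous statement fails for $d\ge3$. In higher dimensions their theorem requires convexity and a constraint on the curvature. The holes of a general domain satisfy no such hypotheses. Thus two questions remain.
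\begin{enumerate}
\item[1.] \emph{Is a spherical shell the maximiser at strong coupling?}
\item[2.] \emph{Is the ball the maximiser among all domains at weak coupling if $d\ge3$?}
\end{enumerate}
We answer both affirmatively.

\subsection{Strong coupling}
The main result of the paper is the following.

\begin{thm}\label{Thm1}
Let $d\ge2$. There is a constant $C_d$ such that, for all $V>0$ and $\alpha\le-C_dV^{-1/d}$, there is a spherical shell $A_{R_1,R_2}$ of volume $V$ with
\[
 \max_{|\Omega|=V}\lambda_1^\alpha(\Omega)=\lambda_1^\alpha(A_{R_1,R_2})\,.
\]
The competitors are all domains of volume $V$, and only the translates of $A_{R_1,R_2}$ attain the maximum.
\end{thm}

Let $s_d$ denote the area of the unit sphere $\dS\subset\dR^d$.

\begin{cor}\label{Cor}
For fixed $V$ and $\alpha\to-\infty$, the optimal radii satisfy
\[
 R_2\sim\left(\frac{(d-1)V|\alpha|}{d\,s_d\log|\alpha|}\right)^{\frac1{d-1}},
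 \qquad R_2-R_1\sim\frac d{d-1}\,\frac{\log|\alpha|}{|\alpha|}\,,
\]
and the maximal eigenvalue equals $-\alpha^2-(d-1+o(1))\,|\alpha|/R_2$.
\end{cor}

The maximisers therefore degenerate, and large coupling asymptotics on a fixed domain, such as those of \cite{PP}, cannot identify them.

\subsection{Weak and intermediate coupling}
At the other end of the range we remove the convexity assumption of \cite{GKP}.

\begin{thm}\label{Thm2}
Let $d\ge2$. There is a constant $c_d>0$ such that, for all $V>0$ and $-c_dV^{-1/d}\le\alpha<0$, balls are the only maximisers of $\lambda_1^\alpha$ among all domains of volume $V$.
\end{thm}

We do not settle the conjecture for $c_d<|\alpha|V^{1/d}<C_d$, and our constants are not explicit. The part of the argument that concerns holes does, however, work for every coupling.

\begin{thm}\label{Thm3}
Let $d\ge2$, $\alpha<0$ and $0<r<R$. For every domain $D$ with $\ov D\subset B_R$ and $|D|=|B_r|$, we have
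$\lambda_1^\alpha(B_R\setminus\ov D)\le\lambda_1^\alpha(A_{r,R})$.
\end{thm}

Our trial functions depend on distance functions, as in the method of parallel coordinates \cite{PW,FK,KL2}. They are constrained to be at least $1$; such an obstacle also appears in \cite{DSZ}. Sets that minimise the perimeter from outside were brought into the Robin problem by Zhao \cite{Zhao}, from whom we borrow the use of intersections of translates and a comparison of boundary terms by the coarea formula. We treat the holes by filling them gradually, in the spirit of Kleiner's approach to isoperimetric inequalities \cite{Kleiner}. We treat the outer boundary first by Almgren's convex hull argument \cite{Almgren}, and then by an expansion of Fuglede type \cite{Fuglede}. The expansion is carried out on an auxiliary surface whose mean curvature is prescribed in terms of $\Omega$, so no regularity theory for maximisers is needed.

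\subsection{Organisation of the paper}
Section~\ref{Sec.pre} reformulates the problem and studies shells. Section~\ref{Sec.holes} contains the estimate for holes and the proof of Theorem~\ref{Thm3}. In Section~\ref{Sec.round} we show that good competitors at strong coupling are asymptotically round. Theorem~\ref{Thm1} and Corollary~\ref{Cor} are proved in Section~\ref{Sec.strong}, and Theorem~\ref{Thm2} in Section~\ref{Sec.weak}.

\section{The spectral problem in spherical shells}\label{Sec.pre}

We write $n:=d-1$ and $\theta:=x/|x|$. The letters $E,F,G,\cC$ denote bounded sets of finite perimeter. We write $P(E)$ for the perimeter, $\p^*E$ for the reduced boundary and $\nu$ for the outer normal, and refer to \cite{AFP} for the standard facts. The perimeter of a ball of volume $v$ is denoted by $I(v)$.

By scaling, $\lambda_1^\alpha(\Omega)=k^2\lambda_1^{\alpha/k}(k\Omega)$. We may therefore fix the eigenvalue and minimise the volume. Given $\s\in(0,1)$, call a domain \emph{admissible} if $\lambda_1^{-\s}(\Omega)\ge-1$, that is,
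\begin{equation}\label{adm}
 \s\int_{\p\Omega}u^2\le\int_\Omega(|\nabla u|^2+u^2)\qquad\text{for all }u\in W^{1,2}(\Omega)\,.
\end{equation}
For Lipschitz $u$, put
\[
 e(u):=|\nabla u|^2+u^2-1\,,\qquad J_E[u]:=\s\int_{\p^*E}u^2-\int_Ee(u)\,.
\]
Then \eqref{adm} reads $J_\Omega[u]\le|\Omega|$. Note that $e(u)\ge0$ if $u\ge1$.

For $\rho>0$, let $\psi$ solve $\psi''+\frac ns\psi'=\psi$ on $(0,\infty)$ with $\psi(\rho)=1$ and $\psi'(\rho)=0$. The function $p:=\psi'/\psi$ has the sign of $s-\rho$. By differentiation,
\begin{equation}\label{Riccati}
 p'=1-p^2-\frac{np}s\,,\qquad s^n\psi^2p'=\rho^n+n\int_\rho^sz^{n-2}\psi\psi'\dd z>0\,.
\end{equation}
So $p$ increases from $-\infty$ to $1$, and there are unique $r<\rho<R$ with $p(r)=-\s$ and $p(R)=\s$. Since $\psi>0$, we have $\lambda_1^{-\s}(A_{r,R})=-1$. The difference $b:=\tanh(s-\rho)-p$ satisfies $b'=-(p+\tanh(s-\rho))b+np/s$, whence
\begin{equation}\label{tanh}
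 0\le\tanh(s-\rho)-p(s)\le\frac n{\min\{s,\rho\}}\,.
\end{equation}
In particular $\rho-r\le\artanh\s$, and $\rho\mapsto r$ is an increasing bijection of $(0,\infty)$. Define $W(0):=0$ and
\[
 W(|B_r|):=|B_\rho|-|B_r|\,,\quad w(r):=\frac{W(|B_r|)}{P(B_r)}\,,\quad
 \Lambda(r):=\psi(r)^2\Big(1-\s^2+\frac{\s n}r\Big).
\]

\begin{lem}\label{Lem.inner}
The function $\Lambda$ is decreasing, $\Lambda(r)\ge(\rho/r)^n$, $|\Lambda'|\le2r^{-1}\Lambda^2\log\Lambda$, and $W'(|B_r|)=\Lambda(r)-1$. Moreover,
\begin{equation}\label{w}
 w(r)=\s\psi(r)^2-r^{-n}\int_r^\rho e(\psi)s^n\dd s\in[\s,\artanh\s]\,.
\end{equation}
\end{lem}

\begin{proof}
Regard $s$ as a function of $(p,\rho)$. Then $\p_ps=s/b$, where now $b:=s(1-p^2)-np$. Hence $\p_p\log\p_\rho s=-np/b^2$, while \eqref{Riccati} gives $\p_p\log(s^n\psi^2p')=np/b^2$. It follows that
\begin{equation}\label{variation}
 \psi^2p'\,s^n\,\p_\rho s=\rho^n\,,\qquad 0<\p_\rho s\le1\,.
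\end{equation}
At $p=-\s$ this gives the formula for $W'$, the lower bound for $\Lambda$, and $\mathrm d\rho/\mathrm dr\le\Lambda$. The other claims about $\Lambda$ follow from
\[
 \log\Lambda(r)=\int_{-\s}^0\Big(\frac nb+\frac{n|p|}{b^2}\Big)\dd p\,,\qquad 0<\p_\rho\log b\le\frac1r\,.
\]
Integrating $(s^n\psi\psi')'=s^n(e(\psi)+1)$ and $(s^np)'\le s^n$ over $(r,\rho)$, we get the identity in \eqref{w} and $w\ge\s$. Finally, write $\psi(r)=\cosh z$. Since $e(\psi)\ge2|\psi'|\sqrt{\psi^2-1}$, we have $w\le\s\cosh^2z-\sinh z\cosh z+z\le\artanh\s$.
\end{proof}

For the limit $\s\to1$ we use the parameters
\[
 h:=\frac{1-\s^2}\s\to0\,,\qquad t:=\log\frac1h\to\infty\,,
\]
so that $\artanh\s\sim t/2$.

\begin{lem}\label{Lem.shell}
For $\s$ close to $1$, one can choose $\rho$ so that $V_\s:=|A_{r,R}|$ is continuous in $\s$,
\begin{equation}\label{stationary}
 \psi(R)^2p'(R)=\Lambda(r)=:1+\mu\,,
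\end{equation}
and, as $\s\to1$,
\begin{equation}\label{asympt}
 R\sim\frac nh\,,\quad R-\rho\sim\rho-r\sim\frac t2\,,\quad\psi(R)^2\sim2tR\,,\quad V_\s\sim s_d\,tR^n\,.
\end{equation}
\end{lem}

\begin{proof}
Let $\rho=\frac nh(1+\frac\xi t)$ with $\xi\in[\frac1{4n},\frac1n]$. On $[r,R]$ we have $p'\ge\s(h-n/\rho)\sim h\xi/t$. So \eqref{Riccati} gives $\psi^2=O(t/h)$ there, and \eqref{tanh} gives $R-r=O(t)$. The same two formulae now yield $\psi^2p'\sim1$ and $\psi(s)\sim\cosh(s-\rho)$ on $[r,R]$. As $p'(R)\sim h\xi/t$ and $p'(r)\sim2h$, we obtain
\[
 R-\rho=\tfrac12\log\frac{4t}{h\xi}+o(1)\,,\qquad\rho-r=\tfrac12\log\frac2h+o(1)\,.
\]
Thus, uniformly in $\xi$,
\[
 |A_{r,R}|=s_d\Big(\frac nh\Big)^n\Big(\tfrac12\log\frac{8t}{h^2}+n\xi-\tfrac12\log\xi+o(1)\Big).
\]
Choose $\xi$ to minimise this volume. The minimum is continuous in $\s$, and $\xi\to\frac1{2n}$, which gives \eqref{asympt}. The derivative of the volume with respect to $\rho$ vanishes at this interior minimum. By \eqref{variation}, this is \eqref{stationary}.
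\end{proof}

Since $W$ is concave, $W'(v)\le W(v)/v$. Lemma~\ref{Lem.inner} therefore gives
\begin{equation}\label{Wder}
 W'(v)=O(t/R)\,,\quad W''(v)=O(tR^{-d-1})\qquad\text{for }\tfrac12|B_R|\le v\le2|B_R|\,.
\end{equation}
Theorem~\ref{Thm1} will be deduced from the following statement.

\begin{prop}\label{Prop.main}
If $\s$ is sufficiently close to $1$, then $|\Omega|\ge V_\s$ for every admissible domain. Equality holds only for translates of the shell of Lemma~\ref{Lem.shell}.
\end{prop}

\section{Domains with holes}\label{Sec.holes}

In this section $\s\in(0,1)$ and $r>0$ are arbitrary, and $\psi,\rho$ correspond to $r$.

\subsection{Parallel coordinates for minimising sets}
We call $F$ \emph{$k$-minimising} if there is $v_0>0$ such that
\[
 P(F)\le P(G)+k|G\setminus F|\qquad\text{whenever }G\supset F\text{ and }|G\setminus F|\le v_0\,.
\]
Put $\delta_F(x):=\sup\{s\ge0:|B_s(x)\setminus F|=0\}$. The next lemma is a version of the familiar Laplacian comparison for the distance from a minimising boundary, \emph{cf.}~\cite{CC}.

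\begin{lem}\label{Lem.dist}
Let $F$ be $\frac nr$-minimising and $\delta=\delta_F$. Then $F=\{\delta>0\}$ up to a null set, and for every Lipschitz $\Phi\ge0$,
\[
 \int_F\Big(-\nabla\delta\cdot\nabla\Phi-\frac{n\Phi}{r+\delta}\Big)\le\int_{\p^*F}\Phi\,.
\]
\end{lem}

\begin{proof}
Let $k=n/r$. If $\delta(x)=0$, then $v(s):=|B_s(x)\setminus F|$ is positive. Comparison with $F\cup B_s(x)$ gives $I(v)\le2v'+kv$ for almost all small $s$, so $v(s)\ge cs^d$. Thus $x$ is not a density point of $F$, and we may assume that $F=\{\delta>0\}$.

By submodularity of the perimeter, $P(G\cap F)\le P(G)+k|G\setminus F|$ whenever $|G\setminus F|\le v_0$. Iterating this and using lower semicontinuity, we see that countable intersections of translates of $F$ are $k$-minimising with the same $v_0$. Up to a null set, $\{\delta>s\}$ is such an intersection, with the translations ranging over a dense subset of $B_s$. Compare it with $\{\delta+\eps\Phi\chi_F>s\}$ and integrate in $s>0$. For small $\eps$, the coarea formula gives
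\[
 \int_F|\nabla\delta|\le\int_F|\nabla\delta+\eps\nabla\Phi|+\eps\int_{\p^*F}\Phi+\eps k\int_F\Phi\,.
\]
Letting $\eps\to0$, we obtain
\begin{equation}\label{crude}
 \int_F(-\nabla\delta\cdot\nabla\Phi-k\Phi)\le\int_{\p^*F}\Phi\,.
\end{equation}
In particular, $\Delta\delta\le k$ in $F$.

Let $\delta$ be twice differentiable at $x\in F$. Its Hessian there annihilates $\xi:=\nabla\delta(x)$ and has eigenvalues $\kappa_i\le1/\delta(x)$ on $\xi^\perp$. For $0<s<\delta(x)$, put $x':=x-s\xi$ and $T:=(1-sD^2\delta(x))^{-1}$. Then
\[
\begin{split}
 \delta(x'+z)&\ge\delta(x+Tz)-|s\xi+Tz-z|\\
 &=\delta(x')+\xi\cdot z+\frac12\sum_{i=1}^n\frac{\kappa_iz_i^2}{1-s\kappa_i}+o(|z|^2)\,.
\end{split}
\]
Averaging over small spheres and using $\Delta\delta\le k$, we get $\sum\kappa_i/(1-s\kappa_i)\le n/r$. By Jensen's inequality, $\sum\kappa_i\le n/(r+s)$. Since $\delta$ is locally semiconcave in $F$, it follows that $\Delta\delta\le n/(r+\delta)$ in the sense of distributions. Test this with $\Phi\min\{\delta/\eta,1\}$, add \eqref{crude} for $\Phi(1-\delta/\eta)_+$, and let $\eta\to0$.
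\end{proof}

On such a set, any trial function can be improved so that each piece of the boundary counts with weight at least $w(r)$.

\begin{lem}\label{Lem.boost}
Let $F$ be $\frac nr$-minimising and $u_{F,r}:=\psi(\min\{r+\delta_F,\rho\})$. For every Lipschitz $u\ge1$,
\[
 J_F\big[\max\{u,u_{F,r}\}\big]\ge\int_{\p^*F}\max\{\s u^2,w(r)\}-\int_Fe(u)\,.
\]
\end{lem}

\begin{proof}
With $s:=\min\{r+\delta_F,\rho\}$, put
\[
 \Phi_1:=|p(s)|\,(\psi(s)^2-u^2)_+\,,\quad\Phi_2:=s^{-n}\int_s^\rho e(\psi)z^n\dd z\,,\quad\Phi:=\min\{\Phi_1,\Phi_2\}\,,
\]
and $\mathsf L:=-\nabla\delta_F\cdot\nabla-n/(r+\delta_F)$. On $F\cap\{u_{F,r}>u\}$ we have $\mathsf L\Phi_2=e(u_{F,r})\ge e(u_{F,r})-e(u)$ and, by \eqref{Riccati},
\[
 \mathsf L\Phi_1\ge(1-p^2)(\psi^2-u^2)+2p^2\psi^2-2|p|u|\nabla u|\ge e(u_{F,r})-e(u)\,.
\]
Elsewhere in $F$ we have $\Phi=0$. Hence $\mathsf L\Phi\ge e(\max\{u,u_{F,r}\})-e(u)$ almost everywhere in $F$. On $\p^*F$, formula \eqref{w} gives $\s\max\{u,u_{F,r}\}^2-\Phi=\max\{\s u^2,w(r)\}$. It remains to apply Lemma~\ref{Lem.dist}.
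\end{proof}

\subsection{Filling the holes}
Fix a Lipschitz function $u_1\ge1$ and define
\[
 \cJ(E):=\sup\{J_E[u]: u\ge u_1\text{ Lipschitz}\}\,.
\]
This functional is lower semicontinuous in $L^1$, and $\cJ(\Omega)\le|\Omega|$ for admissible $\Omega$. On subsets of a fixed bounded set, $\cJ-\s P$ is bounded from below. The minimisation problems for $\cJ$ that appear below therefore have solutions. We work inside a set $\cC$ such that
\begin{equation}\label{container}
 P(G\cap\cC)\le P(G)+\frac nr\,|G\setminus\cC|\qquad\text{for all }G\,.
\end{equation}
Any ball has this property.

\begin{lem}\label{Lem.fill}
Assume \eqref{container}, and put
\[
 \Theta:=\max\big\{\Lambda(r),\,(1-\s^2+\s n/r)\,u_1^2\big\}-1\,.
\]
Let $E\subset\cC$ and $\cJ(E)<\infty$. Suppose that, for some $\gamma>0$,
\begin{equation}\label{stuck}
 \cJ(E)\le\cJ(F)+\int_{F\setminus E}(\Theta-\gamma)
\end{equation}
whenever $E\subset F\subset\cC$ and $|F\setminus E|$ is small enough. Then $E$ is $\frac nr$-minimising.
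\end{lem}

\begin{proof}
Suppose that it is not. Fix $\eps,\eta>0$ with $(1+2\eps)^{-1}e^{-2\eta}\Lambda(r)\ge\Lambda(r)-\gamma/2$. For $v_1>0$, let $F$ minimise $P(F)+\phi(|F\setminus E|)$ over $E\subset F\subset\cC$, where
\[
 \phi(v):=\frac nr\,v\,\max\{1,(v/v_1)^\eps\}\,.
\]
By \eqref{container}, $F$ is a minimiser among all supersets of $E$. Thus $v:=|F\setminus E|$ is positive, and $v\to0$ as $v_1\to0$. Put $k:=\phi(v)/v\ge n/r$. Comparison with supersets of $F$ shows that $F$ is $\frac n{r'}$-minimising, where $n/r':=(1+2\eps)k$. Comparison with subsets gives $P(G)\ge P(F)+k|F\setminus G|$ for $E\subset G\subset F$.

For a Lipschitz function $m\ge0$, take $G=E\cup(F\cap\{m<s\})$ and integrate in $s>0$. By the coarea formula,
\begin{equation}\label{weighted}
 \int_{\p^*E}m\ge\int_{\p^*F}m+\int_{F\setminus E}(km-|\nabla m|)\,.
\end{equation}
We have $e(u)-\s|\nabla(u^2)|\ge(1-\s^2)u^2-1$. So the choices $m=u^2$ and $m=u^2-1$ give, respectively,
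\begin{align}
 J_E[u]-J_F[u]&\ge\int_{F\setminus E}\big((1-\s^2+\s k)u^2-1\big)\,,\label{rate1}\\
 J_E[u]-J_F[u]&\ge\s\big(P(E)-P(F)\big)-v\,.\label{rate2}
\end{align}
By \eqref{rate2} and \eqref{stuck}, $\cJ(F)$ is finite and $P(E)-P(F)=O(v)$.

Let $\zeta:=\min\{\delta_F/\eta,1\}$. The choice $m=1-\zeta$ in \eqref{weighted} now gives $\int_{\p^*E}\zeta=O(v)$. Thus $\zeta\chi_{F\setminus E}$ has total variation $O(v)$, and the Sobolev inequality yields
\[
 |(F\setminus E)\cap\{\delta_F\ge\eta\}|=O(v^{d/n})=o(v)\,.
\]
By Lemma~\ref{Lem.boost}, the supremum defining $\cJ(F)$ may be restricted to $u\ge\max\{u_1,u_{F,r'}\}$. Since $\log u_{F,r'}$ is $1$-Lipschitz, on $\{\delta_F<\eta\}$ we have
\[
 (1-\s^2+\s k)\,u_{F,r'}^2\ge(1+2\eps)^{-1}e^{-2\eta}\Lambda(r')\ge\Lambda(r)-\gamma/2\,.
\]
Hence \eqref{rate1} gives $\cJ(E)\ge\cJ(F)+\int_{F\setminus E}(\Theta-\gamma/2)-o(v)$. This contradicts \eqref{stuck} for small $v_1$.
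\end{proof}

\begin{prop}\label{Prop.hole}
Let $\Omega\subset\cC$ be admissible, let $K\subset\cC$ be measurable with $|K|\le|B_{r_0}|$, and assume \eqref{container} with $r=r_0$. Let $\Pi\ge0$ be a measurable function that vanishes on $K$ and satisfies
\[
 \Pi\le(1-\s^2+\s n/r_0)\,u_1^2-1-\gamma\qquad\text{on }\cC\setminus K
\]
for some $\gamma>0$. Suppose that $X\in\dR$ is such that
\begin{equation}\label{H}
 \int_{\p^*E}\max\{\s u_1^2,w\}-\int_Ee(u_1)+\int_{E\setminus\Omega}\Pi\ \ge\ X+w\,I(|K\setminus E|)
\end{equation}
for all $\Omega\subset E\subset\cC$ and all $w\in[\s,\artanh\s]$. Then
\[
 |\Omega|\ge X+W(|K\setminus\Omega|)\,.
\]
\end{prop}

\begin{proof}
For $0<\vartheta<1$, let $E$ minimise $\cJ(E)+\int_{E\setminus\Omega}\Pi-\vartheta W(|K\setminus E|)$ over $\Omega\subset E\subset\cC$. It suffices to show that the minimum is at least $X$, since we can then compare $E$ with $\Omega$ and let $\vartheta\to1$.

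If $|K\setminus E|=0$, use \eqref{H} with $w=\s$. Otherwise $|K\setminus E|=|B_r|$ with $0<r\le r_0$. Since $\vartheta W'(|B_r|)<\Lambda(r)-1$, the minimality of $E$ gives \eqref{stuck}, possibly with a smaller $\gamma$. So $E$ is $\frac nr$-minimising. Lemma~\ref{Lem.boost} and \eqref{H} with $w=w(r)$ now give $\cJ(E)+\int_{E\setminus\Omega}\Pi\ge X+W(|B_r|)$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm3}}
The trial function $e^{\alpha x_1}$ shows that $\lambda_1^\alpha(A_{r,R})<-\alpha^2$. After scaling, we may thus assume that $\alpha=-\s\in(-1,0)$ and $\lambda_1^{-\s}(A_{r,R})=-1$. Then $r<\rho<R$ are related as in Section~\ref{Sec.pre}.

Suppose that $\lambda_1^{-\s}(B_R\setminus\ov D)>-1$. After a small dilation of $D$, the domain $\Omega=B_R\setminus\ov D$ is still admissible and $|D|>|B_r|$. Take $K=\cC=B_R$, $\Pi=0$ and $u_1=\psi(\max\{|x|,\rho\})$ on $B_R$. By the isoperimetric inequality, \eqref{H} holds with $X=J_{B_R}[u_1]=|B_R|-|B_\rho|$. Proposition~\ref{Prop.hole} gives
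\[
 |D|+W(|D|)\le|B_\rho|=|B_r|+W(|B_r|)\,,
\]
which is impossible because $W$ is increasing. \qed

\section{Asymptotic roundness}\label{Sec.round}

In this section and the next, $r,\rho,R,\psi,\mu$ are those of Lemma~\ref{Lem.shell}. We consider a sequence $\s\to1$ and admissible domains $\Omega=\Omega_\s$ with
\begin{equation}\label{standing}
 |\Omega|\le V_\s\,.
\end{equation}
We pass to subsequences without comment. The constants $c,C>0$ do not depend on $\s$.

\subsection{A barrier principle}
For a function $a\in W^{2,4d}(\dS)\subset C^{1,3/4}(\dS)$, consider the surface and the unit vector field
\[
 \Sigma:=\{|x|=Re^{a(\theta)}\}\,,\qquad Z:=\frac{\theta-\nabla a}{\sqrt{1+|\nabla a|^2}}\,.
\]
The field $Z$ is the outer normal of every dilate of $\Sigma$, and
\begin{equation}\label{Ha}
 \dv Z=\frac{H_a}{|x|}\,,\qquad H_a:=\frac n{\sqrt{1+|\nabla a|^2}}-\dv_\dS\frac{\nabla a}{\sqrt{1+|\nabla a|^2}}\,.
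\end{equation}
Let $y$ be the signed distance from $\Sigma$, positive outside. Almost everywhere, $\nabla y$ equals the value of $Z$ at the nearest point of $\Sigma$. If $a=a_\s$ is bounded in $W^{2,4d}$, it follows that
\begin{equation}\label{tau}
 \tau:=1-Z\cdot\nabla y=\tfrac12|Z-\nabla y|^2\le C(t^2/R)^{3/2}=o(1/R)\quad\text{for }|y|\le3t^2.
\end{equation}

\begin{lem}\label{Lem.barrier}
Let $a$ be bounded in $W^{2,4d}$. Let $x_*\in\ov\Omega\cap\Sigma$, and let $O\supset B_1(x_*)$ be an open set such that $y\le0$ on $\Omega\cap O$ and $y<-t^2$ on $\ov\Omega\cap\p O$. Then the essential infimum of $R\dv Z$ over $\Omega\cap O\cap\{y>-t^2\}$ is at most $n+o(1)$.
\end{lem}

\begin{proof}
Apply the Sobolev inequality to $u^2\chi_\Omega$, where $u$ is a cut-off function, and use \eqref{adm}. This gives
\[
 |\Omega\cap B_s(x_*)|^{n/d}\le C(s'-s)^{-2}|\Omega\cap B_{s'}(x_*)|\qquad\text{for }s<s'\le1\,.
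\]
Since $|\Omega\cap B_{1/2}(x_*)|>0$, De Giorgi's iteration yields $|\Omega\cap B_1(x_*)|\ge c$.

Now let $u:=(e^{\s y}-e^{-\s t^2})_+\chi_O$, so that $\int_\Omega u^2\ge c$. By \eqref{adm} and $\int_{\p\Omega}u^2\ge\int_\Omega\dv(u^2Z)$,
\[
\begin{split}
 0&\le\int_\Omega\big(|\nabla u-\s uZ|^2+\s(h-\dv Z)u^2\big)\\
 &\le\int_\Omega\big(4\tau+\s(h-\dv Z)\big)u^2+2e^{-2\s t^2}|\Omega|\,.
\end{split}
\]
The last term is $o(1/R)$. The claim follows from \eqref{tau} and $hR\to n$.
\end{proof}

\subsection{Convergence to a sphere}
We describe the outermost part of $\Omega$ by the functions
\[
 \varphi(\theta):=\sup\big(\{R/2\}\cup\{s>0:s\theta\in\Omega\}\big)\,,\qquad f:=\log(\varphi/R)\,.
\]

\begin{prop}\label{Prop.round}
After translations, $\Omega\subset B_{(1+o(1))R}$, $\|f\|_{L^1(\dS)}\to0$ and $\int_\dS f\,\theta=0$.
\end{prop}

\begin{proof}
The idea is that $\Omega/R$ is a thin layer whose two sides have total area at most $2s_d+o(1)$, while its convex hull has mean curvature at most $n$ in the limit. Here and below, the mean curvature is the sum of the principal curvatures.

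\step1 We find a set $E\supset\Omega$ with
\begin{equation}\label{thin}
 P(E)\le(2+o(1))\,s_dR^n\,,\qquad|E|=o(R^d)\,.
\end{equation}
Take $u_1=1$, $r_1:=R/t$ and a ball $\cC\supset\Omega$. Let $E$ minimise $\cJ(E)+\frac12(\Lambda(r_1)-1)|E\setminus\Omega|$ over $\Omega\subset E\subset\cC$. By Lemmas~\ref{Lem.fill} and~\ref{Lem.boost},
\[
 w(r_1)P(E)+\tfrac12(\Lambda(r_1)-1)|E\setminus\Omega|\le|\Omega|\le V_\s\,.
\]
If $\rho_1$ corresponds to $r_1$, then \eqref{tanh} gives $\rho_1-r_1\ge\artanh(\s-n/r_1)\sim t/2$. As $w(r_1)\ge\rho_1-r_1$ and $\Lambda(r_1)\ge\rho_1/r_1$, we obtain \eqref{thin}.

\step2 Let $\cK_\s$ be the convex hull of $\ov\Omega/R$. Let $\gamma_\s$ be its Gaussian curvature measure, which assigns to a set the area of its image under the Gauss map. It has mass $s_d$ and is supported in $(\ov\Omega/R)\cap\p\cK_\s$. Let $\fm_\s$ be the perimeter measure of $E/R$.

Take any translations for which the supports of $\gamma_\s$ meet a fixed ball. Along a subsequence, $\ov\Omega/R\to\Omega_\infty$ and $\cK_\s\to\cK$ as closed sets (in the sense of Kuratowski), while $\fm_\s\to\fm$ and $\gamma_\s\to\gamma$ vaguely. Curvature measures are local and weakly continuous \cite[Sec.~4.2]{Sch}, so $\gamma$ is the Gaussian curvature measure of $\cK$. It is supported in the closed set $\Gamma:=\Omega_\infty\cap\p\cK$. We claim that
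\begin{equation}\label{Gauss}
 \gamma\le\cH^n|_\Gamma\,.
\end{equation}

First, if a smooth hypersurface locally encloses $\Omega_\infty$ and touches it at $x$ only, then its mean curvature at $x$ is at most $n$. To see this, write it near $x$ as a radial graph about a point of its inner normal, and fix a small ball around $x$. A dilation by a factor $1+o(1)$ makes it touch $\ov\Omega/R$ in this ball from outside, at a point tending to $x$. Now apply Lemma~\ref{Lem.barrier}.

Next, intersect $\cK$ with a large ball. The support function of the resulting body is twice differentiable at almost every $\theta\in\dS$, with contact point $x(\theta)$ and principal radii $r_i\ge0$. Suppose that $x(\theta)$ lies in $\Gamma$ and inside the ball. The paraboloid with radii $r_i+\eps$ locally encloses $\cK$ and touches it at $x(\theta)$ only. Hence $\sum1/r_i\le n$, and so
\begin{equation}\label{radii}
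 r_1\cdots r_n\ge1\,.
\end{equation}
On the set of these $\theta$, the map $x(\theta)$ is injective because the radii are positive, and its Jacobian is $r_1\cdots r_n$. The area formula gives \eqref{Gauss}.

\step3 Let $x\in\Gamma$, and let $T$ be a supporting hyperplane of $\cK$ at $x$. Let $z_\s\to z$, where $z$ lies in the interior of the corresponding supporting half-space. Denote by $S_\varrho\subset\dS$ the cap of radius $\varrho$ around the direction of $x-z$. We prove the following.
\begin{itemize}
\item[$(*)$] Given $\eps>0$, if $\varrho$ is small enough and then $\s$ is close enough to $1$, the rays from $z_\s$ with directions in $S_\varrho$ meet $\Omega/R$ within distance $\eps\varrho$ of $T$, except for a proportion at most $\eps$ of them.
\end{itemize}
Translate $z_\s$ to the origin. Near $x$, write $T$ as the radial graph of $e^{a_0}$, so that $H_{a_0}=0$. Suppose that the exceptional directions form a set $N\subset S_\varrho$ of proportion greater than $\eps$. We solve
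\[
 H_a=(n+2)|x|-C_\eps\chi_N\quad\text{in }S_{2\varrho}\,,\qquad a=a_0\quad\text{on }\p S_{2\varrho}\,,
\]
where $x$ is the fixed point above. In normal coordinates $\xi$, put $a=a_0+\varrho^2b(\xi/\varrho)$. Then $H_a=-Lb+O(\varrho)$, where $L$ is elliptic with constant coefficients. The remainder is a map $W^{2,4d}\to L^{4d}$ whose size and Lipschitz constant on bounded sets are $O(\varrho)$. By the contraction principle, a solution exists for small $\varrho$, uniformly in $N$, and it differs from the solution of the linear problem by $O(\varrho)$. Since the Green function of $L$ is positive, we can fix $C_\eps$ so large that $b(0)\le-1$. Extend $a$ to $\dS$ with a $W^{2,4d}$ bound independent of $\s$.

Consider the cone over $S_{2\varrho}$, truncated by a large ball. Let $e^\lambda$ be the least factor for which the dilated graph of $e^a$ encloses the part of $\Omega/R$ in this cone. As $x\in\Omega_\infty$ and $\Omega_\infty$ lies below $T$, we have $\varrho^2/2\le\lambda\le C\varrho^2$. On the lateral boundary of the cone, the dilated graph therefore stays a fixed distance above $T$. Inside the cone it is within $C\varrho^2<\eps\varrho/2$ of $T$. So the points of $\Omega/R$ close to it have directions outside $N$, and $R\dv Z\ge n+1$ at the corresponding points of $\Omega$. This contradicts Lemma~\ref{Lem.barrier} and proves $(*)$.

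Now take $z_\s=z$ at unit distance from $x$ on the inner normal to $T$. Since $|E/R|\to0$, all but $o(1)$ of the rays that meet $\Omega/R$ as in $(*)$ both enter and leave $E/R$ within distance $2\eps\varrho$ of $T$. By slicing, and as $\eps$ is arbitrary,
\begin{equation}\label{density}
 \text{$\fm$ has lower $n$-dimensional density at least $2$ at each point of $\Gamma$.}
\end{equation}
With \cite[Thm.~2.56]{AFP} and \eqref{Gauss}, this gives
\begin{equation}\label{chain}
 \fm\ge2\cH^n|_\Gamma\ge2\gamma\,.
\end{equation}

\step4 The translations in Step~2 were arbitrary. So \eqref{density} shows that $\fm_\s(B_1(x))\ge c$ for all $x$ in the support of $\gamma_\s$. By \eqref{thin}, this support is covered by a bounded number of balls of radius $2$. Along a subsequence, it splits into finitely many bounded clusters whose mutual distances tend to infinity. Form the limits of Step~2 for each cluster. The masses of the measures $\gamma$ add up to $s_d$, and those of the measures $\fm$ to at most $2s_d$. Hence equality holds throughout \eqref{chain} for each cluster.

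Fix a cluster with $\gamma\ne0$. By \eqref{radii}, $\cK$ has interior points and is not a slab, so $\p\cK$ is connected. By \eqref{density} and the equality in \eqref{chain}, $\Gamma$ has lower density at least $1$ at each of its points. By $(*)$, the tangent cone of $\cK$ at a point of $\Gamma$ contains every supporting hyperplane there, so $\p\cK$ is differentiable at that point.

Suppose that $\Gamma\ne\p\cK$. Near a relative boundary point of $\Gamma$, the surface $\p\cK$ is a graph of small slope. In the base plane, choose a small open disk that misses the projection of $\Gamma$ but touches it. At the corresponding point, $\Gamma$ has density less than $1$, a contradiction.

Thus $\cH^n|_{\p\cK}=\gamma$. Since $\gamma$ has compact support, $\cK$ is compact and has surface area $s_d$. By \eqref{radii}, its surface area measure is the standard measure on $\dS$. By the uniqueness in Minkowski's problem, $\cK$ is a unit ball. After translations, convexity gives $\cK_\s\to\ov{B_1}$ in the Hausdorff distance, and $\Gamma=\dS$.

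\step5 For $|z|\le\frac14$, let $f_z$ be the function $f$ for the domain $\Omega-Rz$. By $(*)$ and Vitali's covering theorem, $f_z$ converges in $L^1(\dS)$, uniformly in $z$, to the logarithm of the radial function of $B_1-z$. So for each fixed $\eps\in(0,\frac14)$ we eventually have $z\cdot\int_\dS f_z\theta<0$ whenever $|z|=\eps$.

For fixed $\s$, the map $z\mapsto\int_\dS f_z\theta$ is continuous. Indeed, $f_z(\theta)$ is lower semicontinuous in $z$, and its analogue for $\ov\Omega$ is upper semicontinuous. The two agree for almost every $\theta$, since almost every ray from a given point meets the Lipschitz surface $\p\Omega$ only transversally. By Brouwer's theorem the map has a zero $z=o(1)$, and we move the origin to $Rz$.
\end{proof}

\section{Strong coupling}\label{Sec.strong}

\subsection{Proof of Proposition~\ref{Prop.main}}
We keep the sequence \eqref{standing}, placed as in Proposition~\ref{Prop.round}. The proof has six steps.

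\step1 \emph{An auxiliary surface.}
We construct a surface that is more curved than $\p B_R$ where $\Omega$ protrudes through it, and less curved where $\Omega$ falls short of it. Let $\beta$ be the odd, continuous, piecewise linear function with nodes $\beta(0)=0$, $\beta(1)=t^{-1/2}$, $\beta(2)=\frac74$, which is constant on $[2,\infty)$. We claim that there is a function $a$, bounded in $W^{2,\ell}(\dS)$ for each $\ell<\infty$, such that $a\to0$ in $C^1$ and
\begin{equation}\label{PDE}
 -\dv_\dS\frac{\nabla a}{\sqrt{1+|\nabla a|^2}}-na=q\,,\qquad q:=\beta(Y)\,,\quad Y:=R(f-a)\,.
\end{equation}

Choose a smooth, radial, uniformly convex function $L$ with bounded Hessian that equals $\sqrt{1+|\xi|^2}-1$ near $\xi=0$. Choose a smooth function $g$ with $|g'|\le1$ and $g(s)=ns^2/2$ near $s=0$. Put $B(s):=\int_0^s\beta$, and let $a$ minimise
\[
 \int_\dS\Big(L(\nabla a)-g(a)+R^{-1}B\big(R(f-a)\big)\Big)
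\]
over $W^{1,2}(\dS)$. We have $\frac74(|s|-2)\le B(s)\le\frac74|s|$. So the functional is coercive, and comparison with the zero function gives $\|a\|_1+\|\nabla a\|_2\to0$. The Euler--Lagrange equation is uniformly elliptic with a uniformly bounded right-hand side. The standard H\"older gradient and Calder\'on--Zygmund estimates \cite{GT} bound $a$ in every $W^{2,\ell}$. Hence $a\to0$ in $C^1$, and the equation reduces to \eqref{PDE}.

All errors below will be compared with
\[
 \cD:=\int_\dS|q|\min\{|Y|,1\}\,.
\]
The kernel of $\Delta_\dS+n$ consists of the linear functions. Since $|f-a|\le C|q|$ and $\int f\theta=0$, we have $|\int a\theta|\le C\|q\|_1$. Treating the nonlinear part of \eqref{PDE} as a small perturbation, we obtain
\begin{equation}\label{W2}
 \|a\|_{W^{2,\ell}}^\ell\le C_\ell\|q\|_\ell^\ell\le C_\ell'\,\cD\qquad(2\le\ell<\infty)\,.
\end{equation}
In the same way, $\|a\|_{W^{1,2}}\le C\|q\|_{\ell_0}$, where $\ell_0\in(1,2)$ is such that $L^{\ell_0}\subset W^{-1,2}$. Splitting $\dS$ into $\{|Y|\le1\}$ and $\{|Y|>1\}$ gives $\|q\|_{\ell_0}^2\le C(t^{-1/2}\cD+\cD^{2/\ell_0})$. Since also $\|a\|_{W^{1,2}}\to0$, we conclude that
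\begin{equation}\label{small}
 \int_\dS\big(a^2+|\nabla a|^2+|aq|\big)=o(1)\,\cD\,.
\end{equation}

Let $\Sigma,Z,y,\tau$ be associated with $a$ as in Section~\ref{Sec.round}. Then
\begin{equation}\label{tauint}
 \int_{\{|y|\le t\}}\tau\le Ct^3R^{n-2}\,\cD\,.
\end{equation}
Indeed, let $m$ be the sum of $|\nabla a|$ and the maximal function of $|D^2a|$. If $|y(x)|\le t$ and $\theta'$ is the direction of the point of $\Sigma$ nearest to $x$, then $|\theta-\theta'|\le CtR^{-1}|\nabla a(\theta')|$. The usual pointwise estimate for Sobolev functions gives $\tau\le Ct^2R^{-2}(m(\theta)^2+m(\theta')^2)$. Integrate the first term in polar coordinates. For the second, use the area formula for the $W^{1,4d}$ map $(\theta',y)\mapsto Re^{a(\theta')}\theta'+yZ(\theta')$, whose Jacobian is at most $CR^n(1+m)^n$. The maximal theorem and \eqref{W2} with $\ell=2$ and $\ell=n+2$ give \eqref{tauint}.

By \eqref{Ha} and \eqref{PDE},
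\begin{equation}\label{Hq}
 H_a=n+na+q+O(|\nabla a|^2)\,.
\end{equation}
It follows that, for $\s$ close to $1$,
\[
 \Omega\subset\cC:=\{|x|<Re^{a+2t^2/R}\}\,.
\]
Otherwise, consider the least dilate of $\Sigma$ that encloses $\Omega$; its dilation factor is $1+o(1)$. Points of $\Omega$ within distance $t^2$ of it have $Y\ge2$, so $R\dv Z\ge n+1$ there. This contradicts Lemma~\ref{Lem.barrier}. Moreover, $\dv Z\ge-0.8/R$ outside $\cC$. The divergence theorem on $G\setminus\cC$ thus gives \eqref{container} with the radius $r_0:=1.01R$.

\step2 \emph{The trial function.}
Put $t_1:=R-\rho$, and define on $\cC$
\[
 u_1:=\psi(\max\{R+y,\rho\})\,,\qquad M(y):=u_1^2\,.
\]
Extend $u_1$ to a Lipschitz function $u_1\ge1$ on $\dR^d$. Consider the band $-t_1<y<3t^2$, and write $s=|x|$. In the band we have, uniformly,
\begin{equation}\label{band}
 s\sim R\,,\qquad M(y)\sim\cosh^2(y+t_1)\,,\qquad0\le1-\p_sy\le|\nabla a|^2+2\tau=o(1)\,.
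\end{equation}
Also $M(y)\sim2tRe^{2y}$ for $y\ge-3$ in the band, by \eqref{asympt}. With $p=p(R+y)$, a direct computation in the band gives
\begin{equation}\label{j0}
 j_0:=\s\dv(MZ)-e(u_1)=1-M\big[(p-\s)^2+\s(h-\dv Z)+2\s p\tau\big]\,.
\end{equation}
By \eqref{tanh}, $|p-\s|\le C/M+C/R$. So \eqref{tau} and \eqref{Hq} yield
\begin{equation}\label{j0rough}
 j_0=1+O(1/M)+(q+o(1))\,M/R\,.
\end{equation}

Define $y_K$ by $M(y_K)=R/1.8$, so that $y_K=-\frac12\log t+O(1)$. Set
\[
 K:=\{y<y_K\}\,,\qquad\Pi:=(1.9\,M/R-1)\,\chi_{\cC\setminus K}\,.
\]
Since $1-\s^2+\s n/r_0\ge1.98/R$, these data satisfy the assumptions of Proposition~\ref{Prop.hole} that precede \eqref{H}. Since $q\ge-\frac74$, formula \eqref{j0rough} gives
\begin{equation}\label{Pi}
 \Pi\ge\tfrac1{18}\ \text{ and }\ j_0+\Pi\ge0\ \text{ on }\cC\setminus K\,,\qquad j_0\ge-\frac CM\ \text{ for }-t_1<y<y_K\,.
\end{equation}
Finally, put $U:=\{y<0\}$, $S:=\{|x|<\varphi(\theta)\}\supset\Omega$, and
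\[
 b_1:=\int_{\dR^d\setminus K}(\chi_S-\chi_U)\,,\qquad b_2:=|S\setminus(\Omega\cup K)|\,.
\]

\step3 \emph{Estimates along rays.}
We prove \eqref{H} with
\begin{equation}\label{X}
 X=J_U[u_1]-\mu b_1+\tfrac1{18}b_2+c\,tR^n\cD\,.
\end{equation}
All estimates in this step are uniform in $E$ and $w$. Let $\zeta(y)$ be equal to $1$ for $y\le y_K$, equal to $0$ for $y\ge y_K+1$, and linear in between. Let $T:=\{y_K<y<y_K+1\}$. We split the boundary weight as
\[
 \max\{\s M,w\}=w\zeta+N\,.
\]
The function $N=N(y)$ is non-decreasing. It vanishes for $y\le-t_1$ and equals $\s M$ for $y\ge y_K+1$. The coarea formula and the isoperimetric inequality, applied to $\zeta(1-\chi_E)$, give
\[
 \int_{\p^*E}\zeta\ge I(|K\setminus E|)-|T\setminus E|\,.
\]
Since $|Z-\theta|=o(1)$, we have $1\ge Z\cdot\nu+\frac32(\theta\cdot\nu)_-$. Put $j:=\dv(NZ)-e(u_1)$. Then $j=0$ for $y<-t_1$, and $\int_Uj=J_U[u_1]$. Therefore the left-hand side of \eqref{H} is at least
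\begin{equation}\label{rays}
 wI(|K\setminus E|)+J_U[u_1]+\int(\chi_E-\chi_U)j+\int_{E\setminus\Omega}\Pi-w|T\setminus E|
\end{equation}
plus $\frac32\int_{\p^*E}N(\theta\cdot\nu)_-$.

The last term pays for replacing $E$ in \eqref{rays} by the set $\tilde E\supset S$ obtained by filling each ray up to the outermost interval of $E\cup B_{R/2}$. Indeed, let $s_*$ be the last point at which a ray enters $E$, and let $N_*$ be the value of $N$ there. By slicing, the last term contributes at least $\frac32N_*s_*^n$ on this ray. We have $j\le N'+CN/R$ and $\Pi+w\chi_T\le CtN/R$. So, by \eqref{band},
\[
 \int_0^{s_*}(j_++\Pi+w\chi_T)\,s^n\dd s\le(1+o(1))N_*s_*^n\,.
\]

We have $\int_{S\setminus\Omega}\Pi\ge b_2/18$. To obtain \eqref{X}, it remains to show that $\int_\dS\cR\ge c\,tR^n\cD$, where
\[
 \cR(\theta):=\int_0^\infty\Big[(\chi_{\tilde E}-\chi_U)j+\chi_{\tilde E\setminus S}\Pi-w\chi_{T\setminus\tilde E}+\mu(\chi_S-\chi_U)(1-\chi_K)\Big]s^n\dd s\,.
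\]
Let $y_*$ be the value of $y$ at $\varphi(\theta)\theta$. It has the sign of $Y$, and $y_*\sim Y$ within the band. By \eqref{Wder}, the term containing $\mu$ is always $o(R^n)$. There are three cases.

\smallskip
(i) Let $y_*>3$. Then $q=\frac74$. We have $j=j_0$ for $y\ge-3$, and the ray does not meet $T\setminus\tilde E$. So \eqref{j0rough} and \eqref{Pi} give $\cR\ge tR^n$.

\smallskip
(ii) Let $y_*<-3$. Then $q=-\frac74$. In the band, $j=j_0-\dv(\omega Z)$ with $\omega:=\s M-N$. The function $\omega$ takes values in $[0,w]$, has total variation at most $2w$, and satisfies $\omega(-t_1)=\s$ and $\omega(0)=0$. By \eqref{band}, the integral of $\dv(\omega Z)s^n$ along the ray from the level $-t_1$ to a level $y$ is $(\omega(y)+o(t))R^n$. Hence \eqref{j0rough} and \eqref{Pi} give
\begin{align*}
 \int_0^\infty\chi_U\,j\,s^n\dd s&=\big(t_1-\tfrac74t+o(t)\big)R^n\,,\\
 \int_0^\infty(\chi_{\tilde E}\,j+\chi_{\tilde E\setminus S}\Pi)\,s^n\dd s&\ge-\big(\tfrac74e^{-6}t+w+o(t)\big)R^n\,.
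\end{align*}
The term containing $T$ costs at most $(w+o(t))R^n$. Both $t_1$ and $w$ are at most $t/2+o(t)$, so
\[
 \cR\ge\big(\tfrac74(1-e^{-6})-\tfrac32-o(1)\big)tR^n\ge\tfrac15tR^n\,.
\]

\smallskip
(iii) Let $|y_*|\le3$. By \eqref{Pi}, $\cR$ is at least the oriented integral $\int_{Re^a}^{\varphi}(j_0+\mu)s^n\dd s$. The function
\[
 M(y)\big[(p-\s)^2+\s(h-n/R)\big]
\]
equals $1+\mu$ at $y=0$, by \eqref{stationary}. Its derivative is bounded on $[-3,3]$, because there $M$ and $M'$ are $O(tR)$, $p-\s$ and $p'$ are $O(1/R)$, and $h-n/R=O(1/(tR))$. By \eqref{Hq}, $R\dv Z=n+qe^{-a}+O(a^2+|\nabla a|^2+|y|/R)$. Thus \eqref{j0} becomes
\[
 j_0+\mu=\s e^{-a}qM/R+O\big(|y|+t(a^2+|\nabla a|^2)+tR\tau\big)\,.
\]
Since $q$ has the sign of $y_*$, we obtain
\[
 \cR\ge R^n\big(ct|qY|-CY^2-Ct(a^2+|\nabla a|^2)\big)-CtR\int_{\{|y|\le3\}}\tau\,s^n\dd s\,.
\]
The term $CY^2$ is absorbed by the first one, because $t|q|\ge c\sqrt t\,|Y|$ in this case.

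\smallskip
Integrating the three bounds over $\dS$ and using \eqref{small} and \eqref{tauint}, we get $\int_\dS\cR\ge c\,tR^n\cD$, as required.

\step4 \emph{The energy of the auxiliary body.}
We show that
\begin{equation}\label{JU}
 J_U[u_1]=|B_R|-|B_\rho|-\mu\big(|U|-|B_R|\big)+o(1)\,tR^n\cD\,.
\end{equation}
Write $z:=R+y$. Put $\Psi(z):=0$ for $z\le\rho$, and for $z\ge\rho$ put
\[
 \Psi(z):=z^{-n}\int_\rho^ze(\psi)s^n\dd s=\psi\psi'(z)-\frac{z^d-\rho^d}{d\,z^n}\,.
\]
Then $\Psi$ and $\Psi'$ are $O(M)$, and $w_1:=\s M(0)-\Psi(R)=(R^d-\rho^d)/(dR^n)=O(t)$. The divergence theorem for $\Psi Z$ gives
\[
 J_U[u_1]=w_1P(U)+\int_U\Psi\Big(\dv Z-\frac nz\Big)-\int_U\Psi'\tau\,.
\]
By \eqref{tauint}, the last term is $o(1)tR^n\cD$. By \eqref{small}, $P(U)=R^n(s_d+n\int_\dS a+o(1)\cD)$.

In the middle term we use $z\in(\rho,R)$ as the variable on each ray. Let $\bar\tau(\theta)$ be the integral of $\tau$ over this part of the ray. By \eqref{band}, $\mathrm ds/\mathrm dz=1+O(|\nabla a|^2+\tau)$ and $s=z+Ra+O(Ra^2+t|\nabla a|^2+\bar\tau)$. With \eqref{Hq}, this gives
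\[
 \Big(\dv Z-\frac nz\Big)s^n=z^{n-1}\Big(q+na-\frac{nRa}z+O\big(a^2+|\nabla a|^2+|aq|+\bar\tau/R\big)\Big).
\]
Now $\int_\dS(q+na)=0$ by \eqref{PDE}, and $\int_\rho^R\Psi=O(tR)$. So \eqref{small} and \eqref{tauint} yield
\[
 J_U[u_1]=|B_R|-|B_\rho|+\Big(nw_1R^n-nR\int_\rho^R\Psi z^{n-2}\dd z\Big)\int_\dS a+o(1)\,tR^n\cD\,.
\]
By \eqref{Riccati}, \eqref{stationary} and an integration by parts,
\[
 n\int_\rho^R\Psi z^{n-2}\dd z=\big((1+\mu)R^n-\rho^n\big)-\big(R^n-\rho^n-nw_1R^{n-1}\big)\,.
\]
The coefficient of $\int_\dS a$ is therefore $-\mu R^d$. Since $|U|-|B_R|=R^d(\int_\dS a+o(1)\cD)$ and $\mu=O(t/R)$, we arrive at \eqref{JU}.

\step5 \emph{The inequality.}
Put $b_0:=|U|-|B_R|+b_1$. By the definitions of $b_1,b_2$ and by \eqref{standing},
\[
 |K\setminus\Omega|=|U|-|\Omega|+b_1-b_2\ge|B_r|+b_0-b_2\,.
\]
Both $b_0$ and $b_2$ are $o(R^d)$. Moreover,
\[
 |b_1|\le Ct^2R^n\int_\dS\min\{|Y|,1\}\le Ct^3R^n\cD^{1/2}\,,
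\]
so \eqref{small} gives $b_0^2=o(1)R^{2d}\cD$. Recall that $W'(|B_r|)=\mu$. By \eqref{Wder},
\[
 W(|K\setminus\Omega|)\ge|B_\rho|-|B_r|+\mu b_0-o(1)\,tR^n\cD-o(1)\,b_2\,.
\]
Insert this, \eqref{X} and \eqref{JU} into Proposition~\ref{Prop.hole}. The terms containing $\mu$ cancel, and for $\s$ close to $1$ we are left with
\[
 |\Omega|\ge V_\s+c\,tR^n\cD+c\,b_2\,.
\]
By \eqref{standing}, $|\Omega|=V_\s$ and $\cD=b_2=0$. Then \eqref{W2} gives $a=0$, and $f=0$ almost everywhere. Since $\Omega$ is the interior of its closure,
\begin{equation}\label{collar}
 A_{R-1,R}\subset\Omega\subset B_R\,.
\end{equation}
The sequence \eqref{standing} was arbitrary. We have thus proved that, for all $\s$ sufficiently close to $1$, every admissible domain has volume at least $V_\s$, and that those of volume $V_\s$ satisfy \eqref{collar} after a translation.

\step6 \emph{The case of equality.}
Fix such a $\s$, and let $\Omega$ be admissible with $|\Omega|=V_\s$ and \eqref{collar}. Each component of $\Omega$ is admissible, so $\Omega$ is connected. No domain of volume $V_\s$ has $\lambda_1^{-\s}>-1$, since a slightly smaller copy of it would be admissible. So $\lambda_1^{-\s}(\Omega)=-1$, and $\Omega$ maximises this simple eigenvalue at fixed volume.

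Let $u>0$ be the eigenfunction. Hadamard's formula for volume-preserving deformations of the outer sphere shows that
\[
 |\nabla_{\p B_R}u|^2+(1-\s^2-\s n/R)\,u^2
\]
is constant on $\p B_R$. The coefficient of $u^2$ is $p'(R)>0$. Comparing the points of $\p B_R$ at which $u$ is largest and smallest, we see that $u$ is constant there. Thus $u$ has the same Cauchy data as a multiple of $\psi(|x|)$. By unique continuation, the two functions coincide in $\Omega\setminus\{0\}$.

The Robin condition now forces $|p(|x|)|\ge\s$ almost everywhere on $\p\Omega$. Hence $\p\Omega$ does not meet $A_{r,R}$, and so $A_{r,R}\subset\Omega$. The volumes agree, so $\Omega=A_{r,R}$. \qed

\subsection{Proof of Theorem~\ref{Thm1}}
The function $\s\mapsto\s^dV_\s$ is continuous and tends to infinity as $\s\to1$. If $|\alpha|^dV$ is large enough, it therefore equals $\s^dV_\s$ for some $\s$ covered by Proposition~\ref{Prop.main}. Put $k:=|\alpha|/\s$. The shell $k^{-1}A_{r,R}$ has volume $V$, and its eigenvalue $\lambda_1^\alpha$ is $-k^2$. If $|\Omega|=V$ and $\lambda_1^\alpha(\Omega)\ge-k^2$, then $k\Omega$ is admissible and has volume $V_\s$. Hence $k\Omega$ is a translate of $A_{r,R}$. \qed

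\subsection{Proof of Corollary~\ref{Cor}}
In the notation of the previous proof, $\s\to1$ and $k\sim|\alpha|$ as $\alpha\to-\infty$. By \eqref{asympt}, $s_d\,tR^n\sim|\alpha|^dV$ and $t\sim\log R$, so $t\sim\frac dn\log|\alpha|$. The claims follow from $R_2=R/k$, $R_2-R_1\sim t/k$ and $k^2-\alpha^2=\s hk^2\sim nk/R_2$. \qed

\section{Weak coupling}\label{Sec.weak}

We use the strong quantitative isoperimetric inequality of Fusco and Julin \cite[Thm.~1.1]{FJ}. It states that a set $\Omega$ of finite perimeter with $|\Omega|=|B_1|$ can be translated so that
\[
 \int_{\p^*\Omega}(1-\theta\cdot\nu)\le C\big(P(\Omega)-P(B_1)\big)\,,
\]
where $C$ depends only on $d$. Since $\dv\theta=n/|x|$, it implies
\begin{equation}\label{FJ}
 \int_{\Omega\triangle B_1}\Big|1-\frac1{|x|}\Big|=\int_{B_1}\frac1{|x|}-\int_\Omega\frac1{|x|}\le C\big(P(\Omega)-P(B_1)\big)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thm2}]
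We may assume that $|\Omega|=|B_1|$ and that \eqref{FJ} holds. Write $\lambda_1^\alpha(B_1)=-k^2$, so that $k^2=O(|\alpha|)$ as $\alpha\to0$. Let $u_0\ge1$ be the radial solution of $\Delta u_0=k^2u_0$ in $\dR^d$ with $u_0(0)=1$. Fix a smooth radial cut-off function $\zeta\ge0$, equal to $1$ on $B_2$ and to $0$ outside $B_3$. Put $u:=1+\zeta(u_0-1)$. Since $u\ge1$,
\[
 Q:=\int_\Omega(|\nabla u|^2+k^2u^2)+\alpha\int_{\p\Omega}u^2\le\alpha P(\Omega)+\int_\Omega g(|x|)\,,
\]
where $g:=|\nabla u|^2+k^2u^2+\alpha\dv((u^2-1)\theta)$. For $\Omega=B_1$ both sides vanish.

The function $g-k^2$ has size and Lipschitz constant $O(\alpha^2)$. Hence $|g(s)-g(1)|\le C\alpha^2|1-1/s|$, and \eqref{FJ} gives
\[
 Q\le(\alpha+C\alpha^2)\big(P(\Omega)-P(B_1)\big)\,.
\]
If $|\alpha|$ is small in terms of $d$ and $\Omega$ is not a ball, then $Q<0$. By \eqref{Rayleigh}, $\lambda_1^\alpha(\Omega)<\lambda_1^\alpha(B_1)$.
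\end{proof}

\end{document}
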